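\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thmi}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\tC{\tilde{C}}
\def\pp{\mathbb{P}}
\def\cc{\mathbb{C}}
\def\qq{\mathbb{Q}}
\def\zz{\mathbb{Z}}
\def\eps{\varepsilon}
\def\lra{\longrightarrow}
\def\sym{\mathrm{Sym}}
\def\pic{\mathrm{Pic}}
\def\sing{\mathrm{Sing}\,}
\def\cliff{\mathrm{Cliff}}
\def\pf{\mathrm{Pf}}
\def\End{\mathcal{E}nd}
\def\mm{\mathbf{m}}

\begin{document}

\title{Tangent cones at the stable singularities of Prym theta divisors}
\author{Claude}
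\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(P,\Xi)$ be the Prym variety of any \'etale double cover of a complex
curve $C$ of genus $g\geq 23$ and Clifford index at least $5$. We show that
the tangent cones to $\Xi$ at its stable double points span the space of
quadrics through the Prym-canonical curve, and hence cut out this curve.
This is the analogue for Prym varieties of Green's theorem on Jacobians;
Debarre had proved it for a general cover. We also show that the stable
singular locus of $\Xi$ is reduced and irreducible of dimension $g-7$.
\end{abstract}

\begin{center}
{\Large \sc Introduction}
\end{center}

Let $\eta$ be a line bundle of order two on a smooth complex projective curve
$C$ of genus $g$, with canonical bundle $\omega$, and let $\pi:\tC\to C$ be
the associated double cover. Following Mumford \cite{m2}, we realize the Prym
variety and its theta divisor as
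$$P=\{L\in\pic^{2g-2}(\tC)\ |\ Nm(L)=\omega,\ h^0(L)\text{ even}\},\qquad
\Xi=\{L\in P\ |\ h^0(L)\geq 2\}.$$
The points of
$$V=\{L\in P\ |\ h^0(L)\geq 4\}$$
are singular on $\Xi$ and are called its stable singularities. At such a point
the quadratic term of an equation of $\Xi$ is an element $Q_L$ of the space
$$I_2=\ker\big(\sym^2H^0(\omega\eta)\lra H^0(\omega^2)\big)$$
of quadrics containing the Prym-canonical curve in $|\omega\eta|^*$.

For a non-hyperelliptic Jacobian, Green \cite{g}, completing work of Andreotti
and Mayer \cite{am}, proved that the tangent cones at the double points of the
theta divisor span the quadrics through the canonical curve. The corresponding
problem, to recover the Prym-canonical curve from the quadrics $Q_L$, goes back
to Tjurin \cite{t}; see \cite{sv3} and \cite{cm} for surveys. Debarre \cite{d1}
solved it for a general pair $(C,\eta)$. We solve it for every $\eta$ and
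every curve $C$ such that
\begin{equation}\tag{H}\label{H}
\cliff(C)\geq 7,\qquad\text{or}\qquad \cliff(C)\geq 5\ \text{ and }\ g\geq 23.
\end{equation}

\begin{thmi}\label{thm1}
Assume \eqref{H}. Then the quadrics $Q_L$, $L\in V$, span $I_2$. Their
scheme-theoretic intersection is the Prym-canonical curve
$C\subset|\omega\eta|^*$.
\end{thmi}

The proof is given in Section 4. As in \cite{g} and \cite{sv1}, the heat
equation turns a linear form which kills all the $Q_L$ into a first order
deformation of $(P,\Xi)$. Smith and Varley (\cite{sv3}, \cite{sv4}) proposed to
approach the Prym case through the Pfaffian structure of $\Xi$ and the variety
$X$ of effective divisors lying over $\Xi$. We prove that the rank two sheaf on
$\Xi$ given by the Pfaffian structure follows the deformation. The
Fourier--Mukai transform then produces a deformation of $\tC$.

\bigskip
This argument needs $V$ to be reduced of codimension $6$. For a general cover,
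that is a consequence of Welters' theorem \cite{w}, and $V$ is then irreducible
when its dimension is positive (see \cite{d3}). For an arbitrary cover, Mumford
\cite{m2} showed that $\dim\sing\Xi\leq g-6$ outside an explicit list of
curves, and Smith and Varley \cite{sv2} showed that double points are dense in
$V$ when $C$ is not tetragonal and $g\geq 11$. In Section 3 we obtain

\begin{thmi}\label{thm2}
Assume \eqref{H}, and give $V$ its Pfaffian scheme structure.
\begin{enumerate}
\item The scheme $V$ is reduced and irreducible of dimension $g-7$. A general
point of $V$ is a double point of rank $6$ of $\Xi$.
\item Any other component of $\sing\Xi$ has dimension at most $g-10$.
\end{enumerate}
\end{thmi}

The proof is topological. Lefschetz theorems determine the integral cohomology
of $X$ in low degrees (Section 2). The class of the inverse image of a
component of $V$ turns out to involve a denominator $3$, and its integrality
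leaves room for only one component, of multiplicity one.

In Section 5 we deduce that, under \eqref{H}, no other \'etale double cover has
Prym variety $(P,\Xi)$, and that the Prym locus coincides with an
Andreotti--Mayer locus near $(P,\Xi)$. The first statement contradicts a claim
made in \cite{il}; Remark \ref{remil} explains the discrepancy. The second
assertion of Theorem \ref{thm1} fails for some curves of Clifford index $4$ in
every large genus (Remark \ref{remsharp}). We do not treat Clifford indices $5$
and $6$ in genus at most $22$, and we do not decide whether the $Q_L$ span
$I_2$ for Clifford indices $3$ and $4$.

\section{Preliminaries and notation}

We assume \eqref{H} from now on. In particular $g\geq 15$, and $C$ has no pencil
of degree at most $6$. We put $p=g-1=\dim P$, and we write $\sigma$ for the
involution of $\tC$ and $\xi\in H^2(P,\zz)$ for the class of $\Xi$. The theta
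divisor of $\tC$ restricts to $2\Xi$ on $P$. By the hard Lefschetz theorem,
multiplication by $\xi$ is injective on $H^i(P,\qq)$ for $i<p$. We will use this
without further comment.

Since $C$ is not hyperelliptic, the Abel--Prym map
$q\mapsto\cO_{\tC}(q-\sigma q)$, followed by a translation, embeds $\tC$ in $P$.
The image has class $2\xi^{p-1}/(p-1)!$ (\cite{bl} Chapter 12).

Choose a Poincar\'e bundle $\cL$ on $P\times\tC$ whose restrictions $\cL_q$ to
the $P\times\{q\}$ are algebraically trivial, and put $\cH=R^1pr_{1*}\cL$. Fix a
reduced divisor $G$ on $\tC$ of large degree $n$. We have a locally free
resolution
\begin{equation}\label{res}
0\lra\cA\lra\cB\lra\cH\lra 0,\qquad
\cA=pr_{1*}\cL(G),\quad \cB\cong\bigoplus_{q\in G}\cL_q .
\end{equation}
The Chern character of $\cA$ is $n-2\xi$ (\cite{acgh} Chapter VIII), so
$ch(\cH)=2\xi$.

\bigskip
\noindent
{\em The Pfaffian structure}
\bigskip

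Let $L\in P$ and $h=h^0(L)$. On a Zariski neighborhood of $L$, the complex
$\cA\to\cB$ is homotopy equivalent to
$$\mm:\cO^h\lra\cO^h,$$
where $\mm=(m_{ij})$ is a skew-symmetric matrix vanishing at $L$, and
$\pf(\mm)$ is an equation of $\Xi$. This comes from Mumford's description of
$H^0(L)$ as an intersection of two maximal isotropic subspaces (\cite{m1}; see
also \cite{dp}, \cite{sv4}). The scheme structure of $V$ is defined by the
Pfaffians of size $h-2$ of $\mm$. For $h=4$ these are the six entries of $\mm$.
Taking $h=2$, we see that $\cH$ is a vector bundle of rank two on
$\Xi\setminus V$.

If $h=4$ and $s_1,\dots,s_4$ is a basis of $H^0(L)$, then, up to a scalar,
$$Q_L=\pf\,(s_i\,\sigma^*s_j-s_j\,\sigma^*s_i)\in\sym^2H^0(\omega\eta)$$
(see \cite{m2}). This matrix has rank at most $2$ at each point of the curve,
which is why $Q_L\in I_2$. If $h\geq 6$, then $Q_L=0$.

The scheme $V$ is not empty \cite{be}, and its components have codimension at
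most $6$ in $P$. If they all have codimension $6$, then $V$ is Cohen--Macaulay
and, by \cite{dp} Theorem 9,
\begin{equation}\label{classV}
[V]=\frac{\xi^6}{45}.
\end{equation}
These facts about $\mm$, $Q_L$ and $V$ do not depend on \eqref{H}; they hold for
every \'etale double cover with $g\geq 7$.

\section{The cohomology of the divisor variety}

Let $u:\tC^{(2g-2)}\to\pic^{2g-2}(\tC)$ be the Abel map of the symmetric power.
We study the scheme $X=u^{-1}(P)$ and the induced map $f:X\to P$. The image of
$f$ is $\Xi$ and its fibers are the linear systems $|L|$. We denote by $x$ the
class of the ample divisor $\{D\ |\ D\geq q\}$ on any symmetric power of $\tC$,
as well as its restrictions.

The scheme $X$ is open and closed in the inverse image of $|\omega|$ under the
finite flat map $\pi_*:\tC^{(2g-2)}\to C^{(2g-2)}$. It is therefore a local
complete intersection of pure dimension $p$. The normal bundle of a complete
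linear system $|M|$ in a symmetric power is the kernel of a surjection
$H^1(\cO)\otimes\cO\to H^1(M)\otimes\cO(1)$. The bundle $\cO_{|\omega|}(1)$ pulls
back to a line bundle $\mathcal E$ of class $2x$ on $X$. Hence the normal bundle
$N_X$ of $X$ in $\tC^{(2g-2)}$ fits into an exact sequence
\begin{equation}\label{normal}
0\lra N_X\lra H^1(\cO_C)\otimes\cO_X\lra\mathcal E\lra 0 .
\end{equation}
The middle term is the pull-back of the normal bundle of $P$ in
$\pic^{2g-2}(\tC)$.

For $\gamma\in H^*(X,\qq)$ we write $f_*\gamma\in H^*(P,\qq)$ for the class dual
to $f_*(\gamma\cap[X])$. By \eqref{normal}, the excess intersection formula
(\cite{f} Theorem 6.3) and Poincar\'e's formula, we have
$f_*(2x^k)=u_*(x^{k-1})|_P=(2\xi)^k/k!$ for $k\geq 1$. Thus, as in \cite{b2},
\begin{equation}\label{push}
f_*1=0,\quad f_*x=\xi,\quad f_*x^2=\xi^2,\quad f_*x^3=\tfrac23\xi^3,\quad
f_*x^4=\tfrac13\xi^4,\quad f_*x^5=\tfrac2{15}\xi^5 .
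\end{equation}

The description of $\sing X$ in the next proof is known (see \cite{b2},
\cite{sv2}). The dimension count refines Mumford's count of exceptional
singularities \cite{m2}.

\begin{lem}\label{lemsing}
We have $\dim\sing X\leq g-9=p-8$.
\end{lem}

\begin{proof}
Write $D\in X$ as $\pi^*A+B$, with $A$ and $B$ effective and $A$ maximal. The
tangent space $T_DX$ is the annihilator of the image of
$H^0(\omega)\to H^0(\omega_{\tC}|_D)$. The kernel of this map is
$H^0(\omega(-A-\pi_*B))\cong H^0(A)$. So $\dim T_DX=g-2+h^0(A)$, and $D$ is
singular exactly when $h^0(A)\geq 2$.

Move the base points of $|A|$ into $B$. It is then enough to bound the dimension
of an irreducible family $T$ of pairs $(A,B)$ such that $M=\cO_C(A)$ is base
point free, of fixed degree $d$, with fixed $h^0(M)=r+1\geq 2$, and
$\pi_*B\in|\omega M^{-2}|$. Suppose that $\dim T\geq g-8$. Take $M$ general in
the family and put
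$$c=2d-2h^0(M^2)+2,\qquad e=2g-2-2d .$$

By the base point free pencil trick, the Petri map of $M$ has rank at least
$2h^1(M)-h^1(M^2)$. Hence $M$ moves in a family of dimension at most
$h^0(M^2)-1-2r$. Adding the dimensions of $|M|$ and $|\omega M^{-2}|$, we get
$$\dim T\leq h^0(M^2)+h^1(M^2)-2-r=g-1-r-c .$$
Therefore $c\leq 7-r\leq 6$.

Next, $T$ maps with fibers of dimension at most $r$ to
$$T'=\{(M,E)\in\pic^d(C)\times C^{(e)}\ |\ M^2(E)\cong\omega\}.$$
If $e=0$, then $M$ is a theta-characteristic, and $\cliff(C)\geq 5$ gives
$\dim T\leq r\leq(g-6)/2<g-8$. So $e>0$, and $T'$ is a connected \'etale cover of
$C^{(e)}$. It contains the points $(\kappa(-E'),2E')$, where $E'\geq 0$ and
$\kappa$ is a theta-characteristic without sections. Hence $T$ does not dominate
$T'$, and $g-8\leq r+e-1$. Since $d\geq 7$, we find
$$h^0(M^2)=d+1-\frac c2\geq 5,\qquad
h^1(M^2)=\frac{e-c}2+1\geq\frac{g-12}2>1 .$$
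So $M^2$ contributes to the Clifford index, and $\cliff(C)\leq c\leq 6$. This
finishes the proof when $\cliff(C)\geq 7$.

In the remaining case $c=6$ and $g\geq 23$. One of $|M^2|$ and $|\omega M^{-2}|$
is then a $g^s_{2s+6}$ with $s\geq 4$ and $2s+6\leq g-1$. If it defines a
birational map, Castelnuovo's bound gives $g\leq 22$ for $4\leq s\leq 8$, and
$g\leq s+13<2s+7$ for $s\geq 9$. Both are impossible. Otherwise the map has
degree $2$ or $3$. In degree $2$ the image has degree at most $s+3\leq 2s-1$,
hence geometric genus at most $3$. In degree $3$ the image has degree $s$ and is
rational. In both cases $C$ has a pencil of degree at most $6$, a contradiction.
\end{proof}

\begin{prop}\label{proplef}
The varieties $X$ and $\Xi$ are irreducible. For $k\leq 3$,
$$H^{2k}(X,\zz)=\bigoplus_{j=0}^kH^{2k-2j}(P,\zz)\,x^j ,$$
and the fundamental class of any subvariety of codimension $k$ of $X$ is of the
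form $\gamma\cap[X]$ with $\gamma\in H^{2k}(X,\zz)$.
\end{prop}

\begin{proof}
Consider
$$\pp=\{D\in\tC^{(2g-2+n)}\ |\ \cO_{\tC}(D-G)\in P\}.$$
This is a $\pp^{n-1}$-bundle over $P$, and $x$ restricts to the hyperplane class
on its fibers. The map $D\mapsto D+G$ identifies $X$ with the intersection of the
$n$ ample divisors $\{D\geq q\}$, $q\in G$. So $\pp\setminus X$ is smooth and
covered by $n$ affine open sets, and its integral homology vanishes in degrees
greater than $\dim\pp+n-1$. By duality $H^i(\pp,X;\zz)=0$ for $i<p$. Hence
$H^i(\pp,\zz)\cong H^i(X,\zz)$ for $i\leq p-2$. This gives the decomposition and
shows that $X$ is connected. By Lemma \ref{lemsing} and Serre's criterion $X$ is
normal, so it is irreducible.

Let $X'$ be a general linear section of $X$ of dimension $7$. By Lemma
\ref{lemsing} it lies in the smooth locus $X_{sm}$. The Lefschetz theorem for
quasi-projective local complete intersections (\cite{gm} Part II, 1.2) says that
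the pairs $(X,X')$ and $(X_{sm},X')$ are $7$-connected. Thus
$H^i(X,\zz)\cong H^i(X_{sm},\zz)$ for $i\leq 6$. If $Y\subset X$ has codimension
$k\leq 3$, the class of $Y\cap X_{sm}$ therefore extends to some
$\gamma\in H^{2k}(X,\zz)$. The difference $\gamma\cap[X]-[Y]$ comes from
$H_{2p-2k}(\sing X,\zz)$, which is zero.
\end{proof}

\begin{lem}\label{lemclass}
Let $\gamma\in H^{2k}(X,\zz)$, $k\leq 3$, satisfy $f_*(\gamma x^j)=0$ for
$j=0,1,2$. Then
$$\gamma=a\Big(x^2-\xi x+\frac{\xi^2}3\Big),\qquad
f_*(\gamma x^3)=\frac{a\,\xi^5}{45},$$
for a class $a\in H^{2k-4}(P,\zz)$ such that $a\xi^2$ is divisible by $3$.
\end{lem}

\begin{proof}
Write $\gamma=c_0+c_1x+c_2x^2+c_3x^3$ with $c_j\in H^{2k-2j}(P,\zz)$. After
using \eqref{push} and cancelling powers of $\xi$, the three conditions read
\begin{align*}
c_1+c_2\xi+\tfrac23c_3\xi^2&=0,\\
c_0+c_1\xi+\tfrac23c_2\xi^2+\tfrac13c_3\xi^3&=0,\\
c_0+\tfrac23c_1\xi+\tfrac13c_2\xi^2+\tfrac2{15}c_3\xi^3&=0 .
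\end{align*}
The first two give $c_1=-c_2\xi-\frac23c_3\xi^2$ and
$c_0=\frac13c_2\xi^2+\frac13c_3\xi^3$. The third becomes
$\frac1{45}c_3\xi^3=0$, so $c_3=0$. We take $a=c_2$; then $a\xi^2=3c_0$. The
formula for $f_*(\gamma x^3)$ follows from
$\frac2{15}-\frac13+\frac29=\frac1{45}$.
\end{proof}

\section{Proof of theorem \ref{thm2}}

\subsection{The dimension of $V$}

\begin{prop}\label{propdim}
Let $Z$ be an irreducible component of $V$, with its reduced structure. Then $Z$
has codimension $6$ in $P$ and $h^0(L)=4$ for general $L\in Z$. Moreover
$[Z]=a\xi^5/45$, where $a\in H^2(P,\zz)$ and $a\xi^2$ is divisible by $3$.
\end{prop}

\begin{proof}
Let $c\leq 6$ be the codimension of $Z$ and $h\geq 4$ the generic value of $h^0$
on $Z$. Let $Y$ be the component of $f^{-1}(Z)$ which dominates $Z$. It is
generically a $\pp^{h-1}$-bundle over $Z$, so its codimension in $X$ is
$k=c-h+1\leq 3$. Let $\gamma\neq 0$ be the class of $Y$ given by Proposition
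\ref{proplef}. For dimension reasons,
$$f_*(\gamma x^j)=0\quad\text{for }j<h-1,\qquad f_*(\gamma x^{h-1})=[Z].$$
Lemma \ref{lemclass} applies and gives a nonzero class $a\in H^{2k-4}(P,\zz)$.
In particular $k\geq 2$ and $f_*(\gamma x^3)\neq 0$. So $h=4$, and $c$ is $5$ or
$6$. It remains to exclude $c=5$.

In that case $k=2$ and $a$ is an integer. Since $\xi^2/2$ is a primitive
integral class, $a$ is divisible by $3$. Let $L\in Z$ be general and
$F=|L|\cong\pp^3$, so that $\gamma|_F=ax^2$. By Lemma \ref{lemsing}, $X$ is
smooth along $F$. So is $Y$, and $N_{F/Y}$ is trivial. Hence
$$\gamma|_F=c_2(N_{Y/X})|_F=c_2(N_{F/X}).$$
As $h^1(L)=4$, the normal bundle of $F$ in $\tC^{(2g-2)}$ has Chern class
$(1+x)^{-4}$. By \eqref{normal},
$$c(N_{F/X})=\frac{1+2x}{(1+x)^4}=1-2x+2x^2 .$$
So $a=2$, a contradiction.
\end{proof}

\subsection{The scheme $V$ is integral}

Call a nonzero class $a\in H^2(P,\zz)$ {\em admissible} if $a\xi^2$ is divisible
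by $3$ and $a\xi^5/45$ is the class of an effective cycle. A sum of admissible
classes is admissible.

\begin{lem}\label{lemadm}
The class $\xi$ is not the sum of two admissible classes.
\end{lem}

\begin{proof}
We first show that an admissible class $a$ is congruent modulo $3$ to a multiple
of $\xi$. Choose a basis $e_i,e_i'$ of $H^1(P,\zz)$ with $\xi=\sum t_i$, where
$t_i=e_i\wedge e'_i$. The class $a\sum_{k<l}t_kt_l$ is divisible by $3$. Let $y$
be a monomial of degree two involving two distinct indices $i,j$, and let $k,l$
be two further indices. The coefficient of $yt_kt_l$ in this class equals the
coefficient of $y$ in $a$, which is thus divisible by $3$. If $n_i$ is the
coefficient of $t_i$ in $a$, the coefficient of $t_it_jt_k$ is $n_i+n_j+n_k$. So
the $n_i$ are all congruent modulo $3$, which proves the claim.

An admissible class $a$ has type $(1,1)$, since $a\xi^5$ has type $(6,6)$. In
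suitable linear coordinates on $P$ we can write $\xi=\sum\rho_i$ and
$a=\sum\lambda_i\rho_i$, where
$\rho_i=\frac{\sqrt{-1}}2dz_i\wedge d\bar z_i$. We call the real numbers
$\lambda_i$ the eigenvalues of $a$. For a set $I$ of six indices, the form
$\prod_{i\notin I}\rho_i$ has nonnegative integral on any effective cycle of
codimension $6$. Hence $\sum_{i\in I}\lambda_i\geq 0$.

Now suppose that $\xi=a+a'$ with $a$ and $a'$ admissible. Then any six
eigenvalues of $a$ have their sum in $[0,6]$. Exchanging $a$ and $a'$ if
necessary, we have $a=3b$ or $a=3b-\xi$ with $b$ integral. Let
$\beta_1\geq\dots\geq\beta_p$ be the eigenvalues of $b$. Any six of them have
their sum in $[s,s+2]$, where $s=0$ in the first case and $s=2$ in the second.
The polynomial $\prod(t-\beta_i)=(t\xi-b)^p/p!$ has integer coefficients, so
\begin{equation}\label{norm}
\prod_{\beta_i\neq 0}|\beta_i|\geq 1 .
\end{equation}

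Assume that $\beta_6>0$, and put $\mu=(s+2)/6<1$. By the inequality of
arithmetic and geometric means, $\beta_1\cdots\beta_6\leq\mu^6$. For $i\geq 6$ we
have $\beta_i\leq\mu$, and hence also $\beta_i\geq s-5\mu$, because $p\geq 11$.
At most five eigenvalues are negative. So the product in \eqref{norm} is at most
$(1/3)^6(5/3)^5$ if $s=0$, and at most $(2/3)^6(4/3)^5$ if $s=2$. Both numbers
are less than $1$, a contradiction.

Therefore $\beta_6\leq 0$. This forces $s=0$ and $\beta_i=0$ for all $i\geq 6$.
So $b$ is nonzero, with nonnegative eigenvalues of sum at most $2$. By
\eqref{norm}, the list of its nonzero eigenvalues is $(1)$, $(1,1)$ or $(2)$.

In the first two cases the symmetric endomorphism of $P$ attached to $b$ is a
nontrivial idempotent. Then $(P,\Xi)$ is a product, which contradicts the
irreducibility of $\Xi$. In the last case $b$ is the pull-back of an ample class
on an elliptic quotient $E$ of $P$, and its degree on the Abel--Prym curve is
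$2\sum\beta_i=4$. We get a nonconstant map $\tC\to E$ of degree at most $4$,
which transforms $\sigma$ into $-1$ for a suitable origin of $E$. It descends to
a map $C\to\pp^1$ of the same degree, which is impossible.
\end{proof}

We can now prove Theorem \ref{thm2}. Let $Z_i$ be the components of $V$, $k_i$
their multiplicities, and $a_i$ the admissible classes given by Proposition
\ref{propdim}. Since $V$ has pure codimension $6$, formula \eqref{classV} holds
and gives $\sum k_ia_i=\xi$. By Lemma \ref{lemadm} there is a single component,
and it has multiplicity one. Being Cohen--Macaulay, $V$ is reduced.

At a general $L\in V$, the matrix $\mm$ has size $4$ and its six entries define
a smooth subscheme of codimension $6$. They are thus part of a system of local
coordinates, and the equation
$$m_{12}m_{34}-m_{13}m_{24}+m_{14}m_{23}=0$$
of $\Xi$ defines a double point of rank $6$. This proves part 1.

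Near a point of $\Xi\setminus V$, the matrix $\mm$ has size $2$ and $m_{12}$ is an
equation of $\Xi$. There the scheme $X=\{(L,[s])\ |\ \mm(L)s=0\}$ is
$\Xi\times\pp^1$. So part 2 follows from Lemma \ref{lemsing}. \qed

\section{Proof of theorem \ref{thm1}}

We put $P^\circ=P\setminus V$ and $\Xi^\circ=\Xi\setminus V$, and we write
$\cH^\circ$ for the rank two vector bundle $\cH|_{\Xi^\circ}$.

\subsection{The obstruction space of $\cH^\circ$}

\begin{lem}\label{lemdet}
The line bundle $\det\cH^\circ$ is the restriction of a line bundle $\cD$ on $P$
of class $\xi$.
\end{lem}

\begin{proof}
The local rings of $\Xi$ at the points of $V$ are complete intersections of
dimension at least $5$, hence parafactorial. So $\det\cH^\circ$ extends to $\Xi$.
By the Grothendieck--Lefschetz theorem it extends to a line bundle $\cD$ on $P$
(\cite{sga2} Expos\'es XI and XII). On $P\setminus\sing\Xi$, the
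Grothendieck--Riemann--Roch theorem gives
$ch_2(\cH)=\xi\,(c_1(\cD)-\xi)$. Removing $\sing\Xi$ does not change
$H^4(P,\qq)$, and $ch_2(\cH)=0$. Hence $c_1(\cD)=\xi$.
\end{proof}

\begin{prop}\label{propinj}
For any Zariski open set $U\subset P$ which meets $V$, the restriction map
$$H^2(\Xi^\circ,\End_0\cH^\circ)\lra H^2(\Xi^\circ\cap U,\End_0\cH^\circ)$$
is injective.
\end{prop}

\begin{proof}
Consider the symmetric square of the complex $\cA\to\cB$, twisted by $\cD^{-1}$:
$$\cK=\big[\Lambda^2\cA\lra\cA\otimes\cB\lra\sym^2\cB\big]\otimes\cD^{-1},$$
placed in degrees $-2,-1,0$. On $P^\circ$, the cohomology sheaves of
$\cH\otimes^{\mathbf L}\cH$ are $\cH^\circ\otimes\cH^\circ$ in degree $0$ and
$\cH^\circ\otimes\cH^\circ(-\Xi)$ in degree $-1$. Locally on $P^\circ$ we may
replace $\cA\to\cB$ by multiplication by an equation of $\Xi$ on $\cO^2$. This
shows that the summands which belong to the symmetric square are
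$\sym^2\cH^\circ$ and $\Lambda^2\cH^\circ(-\Xi)$. So the cohomology sheaves of
$\cK|_{P^\circ}$ are $\End_0\cH^\circ$ in degree $0$ and the restriction of
$\cN=\cO_\Xi(-\Xi)$ in degree $-1$. We get an exact sequence
\begin{equation}\label{seqK}
\mathbb H^2(P^\circ,\cK)\lra H^2(\Xi^\circ,\End_0\cH^\circ)\lra
H^4(\Xi^\circ,\cN),
\end{equation}
which is compatible with restriction to $U$.

The bundle $\cA\otimes\cA\otimes\cD^{-1}$ is the derived direct image of a line
bundle on $P\times\tC\times\tC$ whose restriction to each $P\times\{(q,q')\}$ has
class $-\xi$. Projecting to $\tC\times\tC$, we see that it has no cohomology in
degrees less than $p$. The same argument applies to
$\cA\otimes\cB\otimes\cD^{-1}$ and to $\cB\otimes\cB\otimes\cD^{-1}$. So the terms
of $\cK$ have no cohomology on $P$ in degrees at most $4$. They are locally free
and $V$ has codimension $6$, so they have none on $P^\circ$ in these degrees.
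Hence $\mathbb H^2(P^\circ,\cK)=0$.

By \eqref{seqK}, it now suffices to prove that
$H^4(\Xi^\circ,\cN)\to H^4(\Xi^\circ\cap U,\cN)$ is injective. The composition
$$H^4(\Xi^\circ,\cN)\lra H^5_V(\Xi,\cN)\lra H^5_{V\cap U}(\Xi\cap U,\cN)$$
factors through this map. The first arrow is injective because
$H^4(\Xi,\cN)=0$, as one sees from the resolution
$\cO_P(-2\Xi)\to\cO_P(-\Xi)$ of $\cN$. The kernel of the second is a quotient of
$H^5_{V\setminus U}(\Xi,\cN)$. This group vanishes: $\Xi$ is Cohen--Macaulay and,
$V$ being irreducible, $V\setminus U$ has codimension at least $6$ in $\Xi$.
\end{proof}

\subsection{The quadrics $Q_L$ span $I_2$}

Let $v\in\sym^2H^0(\omega\eta)^*$ be a linear form which vanishes on $Q_L$ for all
$L\in V$. We have to show that $v$ vanishes on $I_2$.

Identify $P$ with $\cc^p/(\zz^p+\tau\zz^p)$ in such a way that $\Xi$ is the divisor
of Riemann's theta function $\theta(\tau,z)$, and view $v$ as a symmetric matrix.
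The period matrix $\tau+\eps v$ defines a deformation $(P_\eps,\Xi_\eps)$ of
$(P,\Xi)$ over $\cc[\eps]$, where $\eps^2=0$. By the heat equation, $\Xi_\eps$ has
equation
\begin{equation}\label{heat}
\theta+\frac{\eps}{4\pi\sqrt{-1}}\sum_{i,j}v_{ij}
\frac{\partial^2\theta}{\partial z_i\partial z_j}=0 .
\end{equation}
Our assumption on $v$ says that the coefficient of $\eps$ vanishes at every point
of $V$.

\begin{lem}\label{lemdef}
The sheaf $\cH$ extends to a coherent sheaf $\cH_\eps$ on $P_\eps$ which is flat
over $\cc[\eps]$.
\end{lem}

\begin{proof}
Let $U$ be a small affine neighborhood of a general point of $V$, on which $\cH$
is the cokernel of a skew-symmetric $4\times 4$ matrix $\mm$. Trivialize $P_\eps$
over $U$, and write the equation of $\Xi_\eps$ as $\pf(\mm)+\eps\varphi$. A change
of trivialization or of equation, algebraic or analytic, only multiplies
$\varphi$ by a unit and adds to it a function vanishing on $\sing\Xi$. So
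$\varphi$ vanishes on $V\cap U$ by \eqref{heat}.

Since $V$ is reduced, $\varphi$ lies in the ideal generated by the entries of
$\mm$. Up to sign, these entries are the partial derivatives of the Pfaffian.
Hence there is a skew-symmetric matrix $\mm'$ on $U$ such that
$$\pf(\mm)+\eps\varphi=\pf(\mm+\eps\mm').$$
Away from $V$, the cokernel of $\mm+\eps\mm'$ is a rank two vector bundle on
$\Xi_\eps$ which extends $\cH^\circ|_{\Xi^\circ\cap U}$.

Let $o\in H^2(\Xi^\circ,\End\,\cH^\circ)$ be the obstruction to extending
$\cH^\circ$ to a vector bundle on $\Xi_\eps\setminus V$. Its trace is the
obstruction to extending $\det\cH^\circ$. This is zero by Lemma \ref{lemdet},
because $\cD$ is a translate of $\cO_P(\Xi)$ and so extends to $P_\eps$. We have
just seen that $o$ restricts to zero on $\Xi^\circ\cap U$. By Proposition
\ref{propinj}, $o=0$.

Let $\cH^\circ_\eps$ be an extension of $\cH^\circ$, and let $j$ be the inclusion
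of $P^\circ$ in $P$. By \eqref{res}, $\cH$ has depth at least $5$ along $V$. So
$j_*\cH^\circ=\cH$ and $R^1j_*\cH^\circ=0$. The sheaf
$\cH_\eps=j_*\cH_\eps^\circ$ therefore sits in an exact sequence
$$0\lra\cH\stackrel{\eps}{\lra}\cH_\eps\lra\cH\lra 0,$$
which shows that it is coherent and flat.
\end{proof}

\begin{lem}\label{lemcurve}
The Abel--Prym curve $\tC\subset P$ extends to a subscheme
$\tC_\eps\subset P_\eps$ which is flat over $\cc[\eps]$.
\end{lem}

\begin{proof}
Use the principal polarizations to identify $P$ and $P_\eps$ with their duals.
The dual of the inclusion of $P$ in the Jacobian of $\tC$ is then $1-\sigma$. So
the map $\iota:\tC\to P$, $q\mapsto\cL_q$, is the Abel--Prym embedding, up to sign
and translation. If $\mathcal P$ is the normalized Poincar\'e bundle on
$P\times P$, we have $\cL\cong(1\times\iota)^*\mathcal P\otimes pr_2^*L_0$ for a
line bundle $L_0$ on $\tC$. Hence the Fourier--Mukai transform of $\iota_*L_0$ is
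$Rpr_{1*}\cL=\cH[-1]$.

The Fourier--Mukai transform is an equivalence for abelian schemes and commutes
with base change (\cite{mk} Section 1). Applying its inverse to $\cH_\eps[-1]$,
we get a perfect complex on $P_\eps$ whose derived restriction to $P$ is the sheaf
$\iota_*L_0$. Such a complex is a sheaf, flat over $\cc[\eps]$. By Nakayama's lemma
this sheaf is locally generated by one element. Its annihilator therefore defines
a flat subscheme of $P_\eps$ with closed fiber $\iota(\tC)$.
\end{proof}

Let $\zeta\in H^1(\tC,T_{\tC})$ and $\zeta_P\in H^1(P,T_P)$ be the Kodaira--Spencer
classes of $\tC_\eps$ and $P_\eps$, and let
$w,w'\in H^0(P,\Omega^1_P)=H^0(\omega\eta)$. By Lemma \ref{lemcurve} we have
$\zeta\cdot\iota^*w=\iota^*(\zeta_P\cdot w)$ in $H^1(\tC,\cO_{\tC})$. Hence
$$\int_{\tC}(\zeta\cdot\iota^*w)\wedge\iota^*w'=
\frac2{(p-1)!}\int_P(\zeta_P\cdot w)\wedge w'\wedge\xi^{p-1}.$$
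The right-hand side is a fixed nonzero multiple of $v(w\cdot w')$; this is the
usual identification of polarized first order deformations with symmetric forms.
The left-hand side is the Serre pairing of $\zeta$ with the quadratic differential
$\iota^*w\cdot\iota^*w'$. So $v$ factors through the multiplication map
$$\sym^2H^0(\omega\eta)\lra H^0(\omega^2)\subset H^0(\omega_{\tC}^2),$$
and $v$ vanishes on $I_2$. This proves the first assertion of Theorem \ref{thm1}.

For $\cliff(C)\geq 5$, the bundle $\omega\eta$ is very ample and the
Prym-canonical curve is the scheme-theoretic intersection of the quadrics
containing it (\cite{l} Proposition 2.4.2; see also \cite{ls}). This gives the
second assertion. \qed

\begin{rem}\label{remsharp}
For $g\geq 26$, take a cover $C\to\pp^1$ of degree $6$ with monodromy group $S_6$
and with two fibers $2E$ and $2E'$, where $E$ and $E'$ are reduced of degree $3$.
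By the Castelnuovo--Severi inequality this is the only pencil of degree at most
$6$ on $C$, so $\cliff(C)=4$ by \cite{com}. Put $\eta=\cO_C(E'-E)$. Then $E$ spans a
trisecant line of the Prym-canonical curve, and this line lies on every $Q_L$. So
the bound $5$ in the second assertion of Theorem \ref{thm1} cannot be lowered.
\end{rem}

\section{The Torelli and Schottky problems}

\begin{cor}\label{cortorelli}
Assume \eqref{H}. If $(C',\eta')$ defines an \'etale double cover of a smooth curve
with Prym variety isomorphic to $(P,\Xi)$, then $(C',\eta')\cong(C,\eta)$.
\end{cor}

\begin{proof}
Identify the two Prym varieties together with their theta divisors. The stable
singular locus of $(C',\eta')$ has dimension at least $g-7$, so it contains $V$ by
Theorem \ref{thm2}. Hence the quadrics $Q_L$, $L\in V$, vanish on the
Prym-canonical image of $C'$. By Theorem \ref{thm1}, the system
$|\omega_{C'}\eta'|$ maps $C'$ onto $C$. The two curves have the same genus, so
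this map is an isomorphism. Comparing degrees, we see that it pulls $\omega\eta$
back to $\omega_{C'}\eta'$.
\end{proof}

Let $N_{p-6}$ be the locus of period matrices in the Siegel space whose theta
divisor is singular in dimension at least $p-6$. Debarre \cite{d2} proved that the
closure of the Prym locus is a component of the corresponding locus in
$\mathcal A_p$. The method of \cite{am} now shows that no other branch passes
through our period matrix $\tau$.

\begin{cor}
Assume \eqref{H}. The reduced germ of $N_{p-6}$ at $\tau$ is smooth of dimension
$3g-3$. It consists of the period matrices of the Prym varieties of the small
deformations of $(C,\eta)$.
\end{cor}

\begin{proof}
The codifferential of the Prym map is the multiplication map
$\sym^2H^0(\omega\eta)\to H^0(\omega^2)$ (see \cite{b1}), which is surjective for
$\cliff(C)\geq 3$ by \cite{gl}. So the deformations of $(C,\eta)$ give a smooth germ
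in $N_{p-6}$, of codimension $k=\dim I_2$ in the Siegel space. It suffices to show
that $N_{p-6}$ is contained in a smooth germ of codimension $k$.

By Theorem \ref{thm1} there are general points $L_1,\dots,L_k\in V$ such that the
$Q_{L_i}$ form a basis of $I_2$. Let $\Delta_i\subset\cc^p$ be a small
$6$-dimensional ball which is transverse to $V$ at a lift of $L_i$. By Theorem
\ref{thm2}, $\theta(\tau,\cdot)|_{\Delta_i}$ has a nondegenerate critical point
there. This critical point persists for $\tau'$ near $\tau$; let $\phi_i(\tau')$ be
the critical value. By the heat equation, the differential of $\phi_i$ at $\tau$ is
a nonzero multiple of $Q_{L_i}$. So the $\phi_i$ define a smooth germ of
codimension $k$.

Consider a holomorphic arc in $N_{p-6}$ through $\tau$, parametrized by a disc $T$.
The relative singular locus of the theta divisors has an irreducible component $S$
of dimension at least $p-5$ which maps onto $T$. Every component of the central
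fiber of $S$ has dimension at least $p-6$, so this fiber is $V$ by Theorem
\ref{thm2}. Then $S\cap(\Delta_i\times T)$ has positive dimension at $(L_i,0)$, and
this point is isolated in its central fiber. So all nearby theta divisors of the
family have a singular point on $\Delta_i$ close to $L_i$, and $\phi_i$ vanishes on
the arc. Hence the $\phi_i$ vanish on the germ of $N_{p-6}$.
\end{proof}

\begin{rem}\label{remil}
It is asserted in \cite{il} that the tetragonal construction, applied to a cover
$C\to\Gamma$ of degree $4$ of a curve of positive genus, gives isomorphic Prym
varieties, and hence counterexamples to Prym--Torelli of arbitrarily high Clifford
index. This is incompatible with Corollary \ref{cortorelli}. The following
computation, which is independent of the rest of the paper, shows that the
construction gives an isogeny which is not twice an isomorphism.

Suppose that $C\to\Gamma$ is simply branched and that $\tC\to\Gamma$ has monodromy
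group $W=W(D_4)$. Let $R$ be the root lattice and $\Lambda_1,\Lambda_2,\Lambda_3$
the lattices strictly between $R$ and $R^*$. Regard them as sheaves on $\Gamma$, by
taking the direct images of the local systems which they define outside the branch
locus. Modulo torsion, the groups $H^1(\Gamma,\Lambda_i)$ are the lattices of the
three Prym varieties. The tetragonal correspondences act as multiplication by $2$
on $H^1(\Gamma,R\otimes\qq)$. So they are twice isomorphisms only if the three
lattices coincide in this space.

The local monodromies are reflections, and a reflection fixes a vector in each class
of $R^*/R$. Hence the sheaves $\Lambda_1/R\cong R^*/\Lambda_2$ are constant with
fiber $\zz/2$. We have $H^2(\Gamma,R)=R_W=0$. Thus $H^1(\Gamma,\Lambda_1)$ maps onto
$H^1(\Gamma,R^*/\Lambda_2)=H^1(\Gamma,\zz/2)$, while $H^1(\Gamma,\Lambda_2)$ maps to
zero. Finally $H^1(\Gamma,R^*)$ is torsion free, because $(R\otimes\qq/R^*)^W=0$.
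So the lattices are distinct as soon as $\Gamma$ has positive genus.
\end{rem}

\end{document}
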